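\documentclass[12pt]{amsart}

\usepackage{amssymb,latexsym,amsthm,amsmath}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Frobenius instability and Bogomolov's inequality]{Frobenius instability and Bogomolov's inequality in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth polarized variety in characteristic $p>0$. We show that the normalized Harder-Narasimhan polygons of all Frobenius pull-backs of semistable sheaves, and of all tensor products of two semistable sheaves, lie below one explicit curve determined by $\Omega_X$. This curve is their exact upper envelope if $\Omega_X$ is strongly semistable. We deduce versions of Bogomolov's inequality with optimal correction terms. We also prove the converse of a theorem of Mehta and Ramanathan, and we determine how unstable the sheaf underlying a semistable orthogonal bundle in characteristic two can be.
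\end{abstract}

\maketitle

Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field $k$, with a polarization $H$. In characteristic zero, slope semistability is preserved by finite pull-backs, by tensor products and by passing from an orthogonal bundle to its underlying vector bundle, and it implies Bogomolov's inequality $\Delta(E) \cdot H^{n-2} \geq 0$. In characteristic $p>0$ all four statements are false. Many of the counterexamples are direct images under the Frobenius map $F$, see \cite{LP}, \cite{S1}, \cite{HS}. In particular C. Pauly \cite{P} found stable orthogonal bundles over curves in characteristic two whose underlying bundle is destabilized by $F_*\cO_X$, and derived from them counterexamples to Behrend's conjecture.

\bigskip

How badly can these statements fail? For a semistable sheaf $E$ of rank $r$, the instability of the Frobenius pull-backs was bounded linearly in $r$ by N. Shepherd-Barron \cite{SB2} and X. Sun over curves, and by A. Langer \cite{L} in general. Further estimates for the extreme slopes are given in \cite{S2} and \cite{LY}, and over curves the polygon of $F^*E$ is compared with that of an oper in \cite{JP}. Langer \cite{L} proved Bogomolov's inequality with a correction term of order $r^4/p^2$. N. Koseki \cite{Ko} obtained a correction term of order $r^2$, extending a result of \cite{SB1} in rank two.

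\bigskip

In this paper we show that the sheaves $F^e_*\cO_X$ control all four failures, and we obtain sharp bounds from this. Let $a_1 \geq \dots \geq a_n$ be the strong Harder-Narasimhan slopes of $\Omega_X$, and put $a_i^+ = \max(a_i,0)$. Our main result (Theorem \ref{main}) says that for a semistable sheaf $E$ of any rank, the distribution of the strong slopes of $E$ around $\mu(E)$ is dominated, in the order of Harder-Narasimhan polygons, by the distribution of
$$ Z = a_1^+ U_1 + \dots + a_n^+ U_n ,$$
where the $U_i$ are independent and uniform on $[-\frac12, \frac12]$. The same holds for the slopes of a tensor product of two semistable sheaves. If $\Omega_X$ is strongly semistable, no smaller distribution has either property. Over a curve of genus $g \geq 1$ the theorem says that every subsheaf $W \subset F^{e*}E$ of rank $s$ satisfies
$$ p^{-e} \deg W - s \mu(E) \leq (g-1) \frac{s(r-s)}{r}. $$
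The proof regards $F^e_*W$ as a subsheaf of $E \otimes F^e_*\cO_X$. It shows along the way that the tensor product of a semistable sheaf with a strongly semistable sheaf is semistable (Theorem \ref{tensor}).

\bigskip

Taking variances gives Bogomolov's inequality in the form (Theorem \ref{bog})
$$ \Delta(E) \cdot H^{n-2} \geq - \frac{r^2}{12\, H^n} \sum_{i=1}^n (a_i^+)^2 .$$
On a minimal surface of general type with generically semipositive cotangent bundle, and on a semistable family of curves $X \ra C$ with $E$ semistable on the generic fibre, we obtain respectively (Theorems \ref{surf} and \ref{rel})
$$ \Delta(E) \geq - \frac{r^2-1}{12} K_X^2 \qquad \text{and} \qquad \Delta(E) \geq - \frac{r^2-1}{12}\, \omega_{X/C}^2 .$$
Both coefficients are optimal in every characteristic whenever $r$ is a power of $p$ (Proposition \ref{optimal}). We stress that our bounds are uniform in $p$. When $r$ is small compared with $p$, the estimates of \cite{SB2} and \cite{L} are better.

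\bigskip

Section 1 recalls known facts on polygons. Sections 2 and 3 contain the two estimates needed for the main theorem, which is proved in section 4. There we also show that all semistable sheaves are strongly semistable only if $\mu_{\max}(\Omega_X) \leq 0$, which is the converse of a theorem of V. Mehta and A. Ramanathan \cite{MR}. Section 5 treats Bogomolov's inequality. In the last section we return to orthogonal bundles and show that the examples of \cite{P} are extremal among orthogonal bundles of all ranks.

\section{Harder-Narasimhan polygons}

From now on $k$ has characteristic $p>0$, $F$ is the absolute Frobenius of $X$, and $K = k(X)$. We allow $H$ to be any nef and big divisor, and we put $\deg E = c_1(E) \cdot H^{n-1}$. Sheaves are coherent and torsion-free, and tensor operations are taken modulo torsion. An open subset is {\em big} if its complement has codimension at least two. When computing degrees we restrict freely to a big open subset on which the sheaves involved are locally free.

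\bigskip

Let $E$ be a sheaf of rank $r$. For $e \geq 0$ we denote by $\Pi_e(E)$ the least concave function on $[0,1]$ such that
$$ p^{-e} \deg W - \mu(E) \rk W \leq r \, \Pi_e(E) \left( \frac{\rk W}{r} \right) \qquad \text{for all } W \subset F^{e*}E. $$
This is the Harder-Narasimhan polygon of $F^{e*}E$, centered and rescaled. Thus $E$ is semistable if and only if $\Pi_0(E) = 0$, and $E$ is {\em strongly semistable} if $\Pi_e(E) = 0$ for all $e$. We write $\Delta(E) = 2r c_2(E) - (r-1)c_1(E)^2$. We will use the following three results, which hold for nef polarizations.

\begin{itemize}
\item[(A)] For $N \gg 0$ the Harder-Narasimhan factors of $F^{N*}E$ are strongly semistable (\cite{L} Theorem 2.7).
\item[(B)] Tensor products of strongly semistable sheaves are strongly semistable (\cite{RR} Theorem 3.23, \cite{L} Theorem 6.1).
\item[(C)] If $E$ is strongly semistable and $n \geq 2$, then $\Delta(E) \cdot H^{n-2} \geq 0$ (\cite{L} Theorem 3.2).
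\end{itemize}

By (A) the increasing sequence $\Pi_e(E)$ is stationary. We call its limit $\Pi_\infty(E)$. The $r$ slopes of $F^{N*}E$, counted with multiplicity and divided by $p^N$, are for $N \gg 0$ the {\em strong slopes} of $E$. The largest is denoted by $L_{\max}(E)$. We denote by $a_1 \geq \dots \geq a_n$ the strong slopes of $\Omega_X$ and put
$$ \kappa = a_1^+ + \dots + a_n^+ .$$
If $a_n \geq 0$, then $\kappa = \deg \Omega_X$.

\bigskip

The polygon of a bounded real random variable $Y$ is the concave function
$$ \Lambda_Y(u) = \sup \{ \Ex(Yf) \ : \ 0 \leq f \leq 1, \ \Ex(f) = u \}, \qquad 0 \leq u \leq 1. $$
Its derivative is the decreasing rearrangement of $Y$. For example $\Pi_\infty(E) = \Lambda_Y$ if $Y + \mu(E)$ is a strong slope of $E$ chosen at random. Clearly $\Lambda_{Y+Y'} \leq \Lambda_Y + \Lambda_{Y'}$, and $\Lambda_Y \leq \Lambda_{Y+Y'}$ if $Y'$ has mean zero and is independent of $Y$. If $Y$ and $Y'$ have mean zero, then
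\begin{equation} \label{variance}
\Lambda_Y \leq \Lambda_{Y'} \quad \Longrightarrow \quad \Ex(Y^2) \leq \Ex(Y'^2).
\end{equation}
Indeed, for the decreasing rearrangements $y,y'$ an integration by parts gives $\int y(y'-y) \geq 0$, and one concludes by the Cauchy-Schwarz inequality.

\bigskip

Let $U$ be uniform on $[-\frac12,\frac12]$. For an integer $m \geq 1$ let $U^{(m)} = \frac1m (\alpha - \frac{m-1}{2})$, with $\alpha$ uniform on $\{0, \dots, m-1\}$. Then $\Lambda_U(u) = \frac12 u(1-u)$, and $\Lambda_{U^{(m)}}$ is the piecewise linear function which agrees with $\Lambda_U$ at the multiples of $\frac1m$. The variances of $U$ and $U^{(m)}$ are $\frac{1}{12}$ and $\frac{m^2-1}{12m^2}$. Using independent copies of these variables we define, for $q = p^e$,
$$ Z_e = \sum_i a_i^+ U_i^{(q)}, \qquad Z = \sum_i a_i^+ U_i, \qquad \Phi_e = \Lambda_{Z_e}, \qquad \Phi = \Lambda_Z. $$
The variable $U$ has the law of the sum of $U^{(q)}$ and an independent copy of $U/q$. Hence $\Phi_e$ converges to $\Phi$, and
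\begin{equation} \label{parabola}
\Phi_e(u) \leq \Phi(u) \leq \frac{\kappa}{2} u(1-u).
\end{equation}

\section{Subsheaves of a tensor product}

We use the method of instability flags of S. Ramanan and A. Ramanathan \cite{RR}. Its weak point in characteristic $p$ is that these flags are only defined over inseparable extensions of $K$. We avoid this for one factor of the tensor product by treating the two factors one after the other. One-sided semistability of subspaces of a tensor product has also been used by J.-B. Bost and H. Chen \cite{BC} in Arakelov geometry.

\begin{prop} \label{key}
Let $E$ be a semistable sheaf of rank $r$, let $B$ be a sheaf of rank $b$ and let $\cW \subset E \otimes B$ be a subsheaf of rank $m$. Let $P$ be a concave function on $[0,b]$ with $P(0) = 0$. Assume that
\begin{equation} \label{hyp}
p^{-N} \deg J \leq P(\rk J)
\end{equation}
for all $N \gg 0$ and all subsheaves $J \subset F^{N*}B$. Then
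\begin{equation} \label{keyineq}
\deg \cW \leq m \mu(E) + r P(m/r).
\end{equation}
If $B$ is a sheaf of commutative $\cO_X$-algebras and $\cW$ is a $B$-submodule, it suffices to assume \eqref{hyp} for those $J$ which are ideals at the generic point.
\end{prop}

Let $V = E_K$. We say that $\cW$ is {\em balanced} if
\begin{equation} \label{balanced}
\dim \left( \cW_K \cap (V' \otimes B_K) \right) \leq \frac{m}{r} \dim V'
\end{equation}
for every $K$-subspace $V' \subset V$.

\begin{lem} \label{lembal}
If $\cW$ is balanced, then Proposition \ref{key} holds without the assumption that $E$ is semistable.
\end{lem}

\begin{proof}
We may assume $m>0$. We first check that \eqref{balanced} remains true over $\overline{K}$. By induction on $l$, the inequality \eqref{balanced} holds for $\cW_K^{\oplus l} \subset V^{\oplus l} \otimes B_K$ with the same ratio $m/r$: given $V' \subset V^{\oplus l}$, consider the kernel and the image of its projection to the last summand. If $K'/K$ is any extension of degree $l$, a $K'$-subspace of $V \otimes_K K'$ is a $K$-subspace of $V^{\oplus l}$. So \eqref{balanced} holds over $K'$.

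Choose bases of $V$ and $B_K$, put $\Gamma = \bigwedge^m(k^r \otimes k^b)$ and let $w \in \Gamma \otimes K$ be a Pl\"ucker vector of $\cW_K$. By the Hilbert-Mumford criterion, \eqref{balanced} over $\overline K$ says that $w$ is semistable for $\SL(r)$. So for some $d>0$ the image $z$ of $w$ under the evaluation map
$$ \Gamma \lra M := \left( (\Sym^d \Gamma^*)^{\SL(r)} \right)^* $$
is non-zero. This map is homogeneous of degree $d$, equivariant for $\GL(r) \times \GL(b)$ and defined over $\mathbb{F}_p$. The group $\GL(r)$ acts on $M$ by $\det^{dm/r}$. The weights of $\GL(b)$ on $M$ are sums of $d$ weights of $\Gamma$, so they lie in $d\Sigma$, where
$$ \Sigma = \{ \lambda \in [0,r]^b \ : \ \textstyle\sum \lambda_i = m \}. $$
Over a big open subset $z$ defines a non-zero homomorphism
$$ L := (\det \cW)^{d} \otimes (\det E)^{-dm/r} \lra M(B) $$
to the bundle associated with $B$ and the $\GL(b)$-module $M$.

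Since $m>0$, the vector $z$ is unstable for $\GL(b)$. We apply Kempf's theory with the standard norm on cocharacters (\cite{Ke} Theorems 3.4 and 4.2). It attaches to $z$ a weighted flag of $B_K \otimes \overline K$, which is defined over the perfect closure of $K$ and is preserved by every element of $\GL(b)(\overline K)$ fixing the line $\overline K z$. After pull-back by $F^N$ for $N \gg 0$, this flag is given by saturated subsheaves
$$ 0 = J_0 \subset J_1 \subset \dots \subset J_s = F^{N*}B. $$
In a basis adapted to the flag, the optimal cocharacter is proportional to the point of least norm in the convex hull of the weights of $z$. We write this point as $d\lambda$ with $\lambda \in \Sigma$, and we let $\lambda_1 > \dots > \lambda_s$ be the values of $\lambda$ on the quotients $J_j/J_{j-1}$.

The weighted flag induces a filtration of $M$. Let $M_0$ be the graded piece containing the leading term $z_0$ of $z$. By \cite{RR} Proposition 1.12, $z_0$ is semistable for the action of the Levi subgroup twisted by $-d\lambda$. This means that some homogeneous polynomial on $M_0$, of degree $d'>0$, does not vanish at $z_0$ and transforms under the Levi subgroup by the character $dd'\lambda$. Over a big open subset it gives a non-zero homomorphism
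$$ F^{N*}L^{d'} \lra \bigotimes_j \det(J_j/J_{j-1})^{dd'\lambda_j}. $$
We put $\lambda_{s+1} = 0$ and $c_j = \lambda_j - \lambda_{j+1} \geq 0$. Comparing degrees, we get
$$ \deg \cW - m\mu(E) \leq \sum_j c_j \, p^{-N} \deg J_j \leq \sum_j c_j P(\rk J_j). $$
Here $\sum c_j = \lambda_1 \leq r$ and $\sum c_j \rk J_j = m$. As $P$ is concave and $P(0) = 0$, the right-hand side is at most $rP(m/r)$.

Finally, suppose that $B$ is an algebra and $\cW$ a submodule. Multiplication by a unit of $B_K \otimes \overline K$ preserves $\cW_K \otimes \overline K$, hence the line $\overline K z$, hence the flag. The units span $B_K \otimes \overline K$, so the $J_j$ are ideals at the generic point.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Choose a non-zero subspace $V_1 \subset V$ for which the ratio $\dim (\cW_K \cap (V_1 \otimes B_K))/\dim V_1$ is maximal. Then repeat the construction with $V/V_1$ and the image of $\cW_K$. We obtain saturated subsheaves $0 = E_0 \subset \dots \subset E_l = E$ with the following property. If $\cW_i = \cW \cap (E_i \otimes B)$, the subsheaves
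$$ \cW_i/\cW_{i-1} \subset (E_i/E_{i-1}) \otimes B $$
are balanced, of rank $t_i r_i$, where $r_i = \rk (E_i/E_{i-1})$ and $t_1 \geq \dots \geq t_l$. They are $B$-submodules if $\cW$ is one. Lemma \ref{lembal} and a summation by parts give
$$ \deg \cW - m\mu(E) \leq \sum_{i<l} (t_i - t_{i+1}) \left( \deg E_i - \mu(E) \rk E_i \right) + \sum_i r_i P(t_i). $$
The first sum is non-positive because $E$ is semistable. The second is at most $rP(m/r)$ by concavity.
\end{proof}

Taking $P(t) = \mu(B) t + b\, \Pi_\infty(B)(t/b)$ we obtain the following result.

\begin{thm} \label{tensor}
If $E$ is semistable, then $\Pi_0(E \otimes B) \leq \Pi_\infty(B)$ for every sheaf $B$. In particular, the tensor product of a semistable sheaf and a strongly semistable sheaf is semistable. \qed
\end{thm}

\section{Frobenius direct images of the structure sheaf}

We fix $q = p^e$ and put $B_e = F^e_*\cO_X$ and $R = F^{e*}B_e$. These are locally free algebras of rank $q^n$. Let $I$ be the kernel of the evaluation map $R \ra \cO_X$. In local coordinates $x_i$ we have
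$$ R = \cO_X[\xi_1, \dots, \xi_n]/(\xi_1^q, \dots, \xi_n^q), \qquad \xi_i = 1 \otimes x_i - x_i \otimes 1, $$
and $I$ is generated by the $\xi_i$. For a vector bundle $A$ let $T(A) = \bigoplus_l T^l(A)$ be the quotient of $\Sym\, A$ by the $q$-th powers of the local sections of $A$. Then $\mu(T^l(A)) = l\mu(A)$ and $\gr_I R = T(\Omega_X)$. More generally $F^{e*}F^e_*W$ has a filtration with graded sheaf $W \otimes T(\Omega_X)$. For $e=1$ this is the canonical filtration of \cite{S1}. It follows that
\begin{equation} \label{slopepush}
\mu(F^e_*W) = \frac{\mu(W)}{q} + \mu(B_e), \qquad \mu(B_e) = \frac{q-1}{2q} \sum_i a_i.
\end{equation}

\begin{lem} \label{monomial}
Let $N \geq 0$ and let $J \subset F^{N*}R$ be a non-zero subsheaf. There is a subset $D \subset \{0, \dots, q-1\}^n$ with $\rk J$ elements such that
$$ p^{-N} \deg J \leq \sum_{\alpha \in D} (a_1\alpha_1 + \dots + a_n \alpha_n) $$
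and such that the following holds for every $i$.
\begin{itemize}
\item[(i)] If $J$ is an ideal at the generic point, the mean of $\alpha_i$ over $D$ is at least $\frac{q-1}{2}$.
\item[(ii)] If $J$ is the pull-back of a subsheaf of $B_e$, the mean of $\alpha_i$ over $D$ is at most $\frac{q-1}{2}$.
\end{itemize}
\end{lem}

\begin{proof}
After a further pull-back we may assume that the Harder-Narasimhan factors $A_1, \dots, A_s$ of $F^{N*}\Omega_X$ are strongly semistable. We first replace $J$ by $\gr_I J \subset T(F^{N*}\Omega_X)$. Next we give the $A_j$ sufficiently general decreasing integral weights, filter $T(F^{N*}\Omega_X)$ accordingly, and pass again to the graded sheaf. This does not change the rank or the degree, and it yields a direct sum of subsheaves
$$ J_\nu \subset T^{\nu_1}(A_1) \otimes \dots \otimes T^{\nu_s}(A_s). $$
The sheaf on the right is a quotient of $\bigotimes A_j^{\otimes \nu_j}$ of the same slope, so it is semistable by (B). Therefore $\deg J \leq \sum_\nu \rk J_\nu \sum_j \nu_j \mu(A_j)$.

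Choose a basis $\xi_1, \dots, \xi_n$ of the generic fibre of $F^{N*}\Omega_X$ adapted to its filtration. The generic fibre of $\bigoplus J_\nu$ is the limit of that of $\gr_I J$ in the Grassmannian of $K[\xi]/(\xi_1^q, \dots, \xi_n^q)$, under a one-parameter subgroup of the torus rescaling the $\xi_i$. A further limit under a general one-parameter subgroup is spanned by monomials $\xi^\alpha$, $\alpha \in D$, and has the same dimension in each multidegree $\nu$. This proves the inequality.

(i) In this case $\gr_I J$ is generically an ideal, and so are its limits. Thus $D$ meets each line parallel to a coordinate axis in a final segment, which gives the claim.

(ii) Let $S \subset B_e$. The generic fibre of $F^{e*}S$ is $K \otimes_{K^q} S_K \subset K \otimes_{K^q} K$. It is stable under the Hasse derivatives $\partial^{(\beta)}$, $0 \leq \beta_i < q$, acting on the first factor. Up to sign these induce on $\gr_I R$ the $K$-linear operators $\xi^\alpha \mapsto \binom{\alpha}{\beta} \xi^{\alpha - \beta}$. Hence $\gr_I F^{e*}S$ is generically a subcomodule for the coproduct $\xi_i \mapsto \xi_i \otimes 1 + 1 \otimes \xi_i$. This property is preserved by field extensions, by linear changes of the $\xi_i$ and by limits. So the span of the $\xi^\alpha$, $\alpha \in D$, is stable under the same operators. Now $\binom{\alpha_i}{p^j}$ is congruent modulo $p$ to the $j$-th $p$-adic digit of $\alpha_i$. It follows that $D$ is stable under lowering a non-zero digit by one. So each digit has mean at most $\frac{p-1}{2}$ over $D$, and $\alpha_i$ has mean at most $\frac{q-1}{2}$.
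\end{proof}

\begin{prop} \label{ideals}
\begin{itemize}
\item[(i)] Let $N \geq e$ and let $J \subset F^{N*}B_e$ be a subsheaf of rank $uq^n$ which is an ideal at the generic point. Then
$$ p^{-N} \deg J \leq q^n \left( u \mu(B_e) + \Phi_e(u) \right). $$
\item[(ii)] If $a_n \geq 0$, then $B_e$ is semistable.
\item[(iii)] We have $L_{\max}(B_e) \leq \frac{q-1}{q} \kappa$.
\end{itemize}
\end{prop}

\begin{proof}
Let $f$ be the characteristic function of the set $D$ attached by Lemma \ref{monomial} to a subsheaf $J \subset F^{N*}B_e = F^{(N-e)*}R$ of rank $uq^n$. Then $\Ex(f) = u$ for the uniform measure on $\{0, \dots, q-1\}^n$. By \eqref{slopepush} the inequality of the lemma reads
$$ q^{-n} p^{-N} \deg J - u\mu(B_e) \leq \sum_i a_i \, \Ex\big(U_i^{(q)} f\big). $$
If $J$ is generically an ideal, all the expectations are non-negative. We can then drop the terms with $a_i<0$, and the right-hand side is at most $\Ex(Z_e f) \leq \Phi_e(u)$. If $J$ comes from a subsheaf of $B_e$, all the expectations are non-positive, which gives (ii). Part (iii) follows from $\sum a_i\alpha_i \leq (q-1)\kappa$.
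\end{proof}

\noindent
{\bf Remark.} Part (ii) is a variant of X. Sun's theorem \cite{S1} on the stability of $F_*L$, and its proof follows the same idea. We need it only to show that our bounds are attained.

\section{Frobenius pull-backs of semistable sheaves}

\subsection{The upper envelope of the polygons}

\begin{thm} \label{main}
Let $E$ and $E'$ be semistable sheaves of arbitrary ranks on $X$.
\begin{itemize}
\item[(i)] For every $e$ we have $\Pi_e(E) \leq \Pi_\infty(B_e)$ and $\Pi_e(E) \leq \Phi_e$.
\item[(ii)] We have $\Pi_\infty(E) \leq \Phi$ and $\Pi_0(E \otimes E') \leq \Phi$.
\item[(iii)] If $\Omega_X$ is strongly semistable, then $\Phi$ is the supremum of the $\Pi_\infty(E)$, and also of the $\Pi_0(E \otimes E')$. If moreover $\deg \Omega_X \geq 0$, then $B_e$ is semistable and $\Pi_e(B_e) = \Phi_e$.
\end{itemize}
\end{thm}

\begin{proof}
Let $r = \rk E$ and let $W \subset F^{e*}E$ be a subsheaf of rank $ur$. By the projection formula $\cW = F^e_*W$ is a $B_e$-submodule of $E \otimes B_e$, of rank $urq^n$. By \eqref{slopepush}
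\begin{equation} \label{transfer}
\deg \cW - \mu(E \otimes B_e) \rk \cW = q^n \left( p^{-e} \deg W - \mu(E) \rk W \right).
\end{equation}
Hence $\Pi_e(E) \leq \Pi_0(E \otimes B_e)$, and Theorem \ref{tensor} gives the first inequality of (i). By Proposition \ref{ideals} (i) we may also apply Proposition \ref{key} with $P(t) = \mu(B_e)t + q^n\Phi_e(t/q^n)$. It bounds the left-hand side of \eqref{transfer} by $rq^n\Phi_e(u)$. This proves (i). Part (ii) follows from (i), \eqref{parabola} and Theorem \ref{tensor}.

In (iii) all the $a_i$ are equal to $a = \mu(\Omega_X)$. If $a<0$, then $\Phi = 0$ and there is nothing to prove. If $a \geq 0$, then $B_e$ is semistable by Proposition \ref{ideals} (ii). The quotient $I^l/I^{l+1}$ has slope $la$, and its rank is the number of $\alpha \in \{0, \dots, q-1\}^n$ with $\sum \alpha_i = l$. So the subsheaves $I^l \subset F^{e*}B_e$ realize the vertices of $\Phi_e$. Thus
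$$ \Phi_e = \Pi_e(B_e) \leq \Pi_0(B_e \otimes B_e), $$
and we let $e$ tend to infinity.
\end{proof}

Applying (ii) and \eqref{parabola} to the Harder-Narasimhan factors of an arbitrary sheaf $E$, we obtain
\begin{equation} \label{lmax}
L_{\max}(E) \leq \mu_{\max}(E) + \frac{\kappa}{2}.
\end{equation}

\bigskip
\noindent
{\bf Remark.} Whenever $a_n \geq 0$, the sheaves $B_e$ are themselves semistable. By (i) the supremum of the $\Pi_\infty(E)$ over all semistable $E$ is then the supremum of the $\Pi_\infty(B_e)$. We do not claim that it equals $\Phi$ when $\Omega_X$ is not strongly semistable.

\bigskip
\noindent
{\bf Remark.} Over a curve of genus $g \geq 2$, the smallest strong slope of a semistable bundle $E$ of rank $r$ is at least $\mu(E) - (g-1)\frac{r-1}{r}$. A bundle with positive strong slopes is ample \cite{Ba}, so every semistable bundle of slope at least $g-1$ is ample. The number $g-1$ is optimal: $B_e$ has slope $(g-1)(1-p^{-e})$, and it is not ample because $F^{e*}B_e$ maps onto $\cO_X$.

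\subsection{The converse of a theorem of Mehta and Ramanathan}

We now determine, with no assumption on $\Omega_X$, when the envelope is zero.

\begin{thm} \label{converse}
For $H$ ample the following conditions are equivalent.
\begin{itemize}
\item[(a)] $\mu_{\max}(\Omega_X) \leq 0$.
\item[(b)] Every semistable sheaf on $X$ is strongly semistable.
\item[(c)] Every tensor product of semistable sheaves on $X$ is semistable.
\end{itemize}
\end{thm}

\begin{proof}
That (a) implies (b) is \cite{MR} Theorem 2.1, and (b) implies (c) by (B). If (c) holds and $E$ is semistable, then the quotient $\Sym^p E$ of $E^{\otimes p}$ and its subsheaf $F^*E$ are semistable, since the three sheaves have the same slope. So (c) implies (b).

Assume (b) and (c), and suppose that the part $A \subset \Omega_X$ of positive slopes in the Harder-Narasimhan filtration is non-zero. Let $\cF \subset T_X$ be the annihilator of $A$. All slopes of $T_X/\cF$ are negative. All slopes of $\cF$ are non-negative, hence so are those of $\bigwedge^2 \cF$ and $F^*\cF$. These two sheaves therefore have no non-zero maps to $T_X/\cF$, and $\cF$ is closed under brackets and $p$-th powers.

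Let $S \subset F_*\cO_X$ be the sheaf of functions killed by $\cF$. On a big open subset $S$ is locally generated, as an algebra, by a part $x_1, \dots, x_a$ of a system of coordinates, with $dx_1, \dots, dx_a$ a basis of $A$ (see \cite{E}). So $\gr_I F^*S = T(A)$, with $q = p$, and this sheaf has slope $\frac{p-1}{2}\deg A > 0$. Hence the maximal destabilizing subsheaf $G$ of $F_*\cO_X$ has positive slope. The multiplication $G \otimes G \ra F_*\cO_X$ is non-zero. By (c) this gives $2\mu(G) \leq \mu(G)$, a contradiction.
\end{proof}

\section{Bogomolov's inequality}

\subsection{Varieties of any dimension}

\begin{thm} \label{bog}
Let $n \geq 2$ and let $E$ be a semistable sheaf of rank $r$. Then
$$ \Delta(E) \cdot H^{n-2} \geq - \frac{1}{12\,H^n} \min \Big( r^2 \sum_i (a_i^+)^2, \ (r^2-1)\kappa^2 \Big). $$
\end{thm}

\begin{proof}
If a sheaf $G$ of rank $r$ has a filtration with factors $G_j$ of rank $r_j$, then
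\begin{equation} \label{disc}
\frac{\Delta(G)}{r} = \sum_j \frac{\Delta(G_j)}{r_j} - \sum_j r_j \left( \frac{c_1(G_j)}{r_j} - \frac{c_1(G)}{r} \right)^2.
\end{equation}
As in \cite{L}, we apply this to the Harder-Narasimhan filtration of $F^{N*}E$ for $N \gg 0$. Let $Y + \mu(E)$ be a strong slope of $E$ chosen at random. By (C) and the Hodge index theorem
$$ \Delta(E) \cdot H^{n-2} \geq - \frac{r^2}{H^n} \Ex(Y^2). $$
By Theorem \ref{main} we have $\Lambda_Y \leq \Lambda_Z$, so \eqref{variance} gives $\Ex(Y^2) \leq \frac{1}{12}\sum (a_i^+)^2$. Moreover $\Lambda_Y$ is linear between consecutive multiples of $\frac1r$. Hence \eqref{parabola} gives $\Lambda_Y \leq \Lambda_{\kappa U^{(r)}}$, and so $\Ex(Y^2) \leq \frac{r^2-1}{12r^2}\kappa^2$.
\end{proof}

\subsection{Surfaces}

On a surface an inequality for one polarization implies the same inequality for all of them. We recall the argument, which is that of \cite{L} and \cite{Ko}.

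\begin{lem} \label{wall}
Let $n=2$ and $c \geq 0$. Assume that $\Delta(E) \geq -c(r^2-1)$ for all $r$ and all $H$-semistable sheaves $E$ of rank $r$. Then the same holds for $H'$-semistable sheaves, for every numerically non-trivial nef $\mathbb{Q}$-divisor $H'$.
\end{lem}

\begin{proof}
We use induction on $r$. Let $E$ be $H'$-semistable but not $H$-semistable, and put $H_t = (1-t)H' + tH$. For a non-zero $G \subset E$ let $\eta_G = c_1(G)/\rk G - c_1(E)/r$. If $\eta_G \cdot H > 0$, there is a unique rational $t_G \in [0,1)$ with $\eta_G \cdot H_{t_G} = 0$. The number $\eta_G \cdot H$ takes only finitely many positive values, and the numbers $\eta_G \cdot H' \leq 0$ have bounded denominators. So $t_G$ attains a minimum $t$, and it does so at a saturated $G$. Then $E$, $G$ and $E/G$ are $H_t$-semistable of the same slope, and $\eta_G^2 \leq 0$ by the Hodge index theorem. Let $r_1, r_2$ be the ranks of $G$ and $E/G$. By \eqref{disc} and induction
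$$ \frac{\Delta(E)}{r} \geq -c \left( r - \frac{1}{r_1} - \frac{1}{r_2} \right) \geq -c \left( r - \frac1r \right), $$
as required.
\end{proof}

\begin{thm} \label{surf}
Let $X$ be a minimal surface of general type and let $E$ be a sheaf of rank $r$ which is semistable for some numerically non-trivial nef divisor.
\begin{itemize}
\item[(i)] If $\mu_{\min}(\Omega_X) \geq 0$ with respect to $K_X$, then $\Delta(E) \geq -\frac{r^2-1}{12} K_X^2$.
\item[(ii)] If $X$ is not uniruled, then $\Delta(E) \geq -\frac{r^2-1}{12} \big( \frac{p}{p-1} \big)^2 K_X^2$.
\end{itemize}
\end{thm}

\begin{proof}
We take $H = K_X$, so that $a_1 + a_2 = K_X^2$. By Theorem \ref{bog} and Lemma \ref{wall} it suffices to show that $\kappa = K_X^2$ in case (i), and that $\kappa \leq \frac{p}{p-1}K_X^2$ in case (ii).

(i) We must show that $a_2 \geq 0$. If $\Omega_X$ is unstable, its factors have rank one and $a_2 = \mu_{\min}(\Omega_X)$. Suppose that $\Omega_X$ is semistable and $a_2<0$. Then $\kappa = a_1$. Theorem \ref{main} for $E = \Omega_X$ gives $a_1 - \frac12 K_X^2 \leq \frac14 a_1$. Hence $a_1 \leq \frac23 K_X^2$ and $a_2 > 0$, a contradiction.

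(ii) By (i) we may assume that $T_X$ has a saturated line subsheaf $M$ with $M \cdot K_X = -a_2 > 0$. Any map $F^*M \ra T_X/M$ is zero for degree reasons, so $M$ is closed under $p$-th powers. The quotient $\pi : X \ra X'$ by $M$ is a purely inseparable map onto a normal surface, and $\pi^*K_{X'} = K_X - (p-1)M$ by \cite{E}. Since $X'$ is not uniruled, $K_{X'}$ has non-negative degree on every ample class by \cite{MM}. As $K_X$ is a limit of pull-backs of ample classes, we get $(p-1) M \cdot K_X \leq K_X^2$. Thus $\kappa = a_1 = K_X^2 + M \cdot K_X \leq \frac{p}{p-1}K_X^2$.
\end{proof}

\subsection{Families of curves}

Let $f : X \ra C$ be a morphism from a smooth projective surface onto a smooth curve. We assume that the generic fibre is smooth and geometrically connected of genus $g \geq 2$, and that all fibres are reduced nodal curves without $(-1)$-curves. Then $\omega = \omega_{X/C}$ is nef \cite{Sz}. A. Moriwaki \cite{Mo} proved that $\Delta(E) \geq 0$ if $E$ is strongly semistable on the generic fibre. For semistable sheaves we obtain the following.

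\begin{thm} \label{rel}
If a sheaf $E$ of rank $r$ on $X$ is semistable on the generic fibre of $f$, then
$$ \Delta(E) \geq - \frac{r^2-1}{12}\, \omega^2. $$
\end{thm}

\begin{proof}
Since $\Delta(E) \geq \Delta(E^{**})$, we may assume that $E$ is locally free. Let $C' \ra C$ be a finite morphism of degree $d$ from a smooth curve of genus $g' \geq 2$, and let $X'$ be the minimal resolution of $X \times_C C'$. The family $f' : X' \ra C'$ is of the same kind as $f$, and $\omega_{X'/C'}$ is the pull-back of $\omega$. So $K_{X'}$ is nef and
$$ K_{X'}^2 = d\,\omega^2 + 8(g-1)(g'-1) > 0. $$
Away from the nodes of the fibres, $\Omega_{X'}$ is an extension of the nef line bundle $\omega_{X'/C'}$ by the nef line bundle $f'^*K_{C'}$. So Theorem \ref{surf} (i) applies to $X'$. Semistability of a vector bundle on a curve is preserved by extension of the base field, so the pull-back of $E$ is semistable for the class of a fibre. Therefore
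$$ d\,\Delta(E) \geq - \frac{r^2-1}{12} \left( d\,\omega^2 + 8(g-1)(g'-1) \right). $$
Composing $C' \ra C$ with Frobenius maps, we can let $d$ tend to infinity with $g'$ fixed.
\end{proof}

\begin{prop} \label{optimal}
Let $r = p^e$.
\begin{itemize}
\item[(i)] There are smooth families with $\omega^2>0$ carrying a bundle of rank $r$ for which equality holds in Theorem \ref{rel}.
\item[(ii)] The coefficient $\frac{r^2-1}{12}$ in Theorem \ref{surf} (i) cannot be lowered.
\end{itemize}
\end{prop}

\begin{proof}
In every characteristic there are smooth families $X \ra C$ with $\omega^2>0$, see \cite{Sz}. We may assume that $C$ has genus $g' \geq 2$. Following Szpiro, we let $X_m \ra C$ be the base change by the $m$-th power of the Frobenius of $C$. Its relative canonical bundle satisfies $\omega_m^2 = p^m\omega^2$.

Let $\varphi : X_m \ra X_{m+e}$ be the relative Frobenius map, of degree $r$, and put $E = \varphi_*\cO_{X_m}$. As in section 3, $\varphi^*E$ has a filtration with quotients $\omega_m^i$ for $0 \leq i < r$. For a non-zero subsheaf $S \subset E$, the indices $i$ occurring in the induced filtration of $\varphi^*S$ have mean at most $\frac{r-1}{2}$, by the proof of Lemma \ref{monomial} (ii) on the geometric generic fibre. Since $\omega_m$ is nef, $E$ is semistable for every nef divisor. By \eqref{disc}
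$$ r\Delta(E) = \Delta(\varphi^*E) = -r \sum_{i=0}^{r-1} \Big( i - \frac{r-1}{2} \Big)^2 \omega_m^2 = - \frac{r^2(r^2-1)}{12}\, \omega_m^2. $$
Hence $\Delta(E) = -\frac{r^2-1}{12}\,\omega_{m+e}^2$, which proves (i). The surfaces $X_{m+e}$ satisfy the assumption of Theorem \ref{surf} (i), and $K_{X_{m+e}}^2/\omega_{m+e}^2$ tends to $1$ as $m$ tends to infinity. This proves (ii).
\end{proof}

\noindent
{\bf Remark.} The same examples, with $H = K_{X_{m+e}}$ and $e$ large, show that the factor $\frac{1}{12}$ is optimal in each of the two bounds of Theorem \ref{bog}.

\section{Orthogonal bundles in characteristic two}

In this section $p=2$. An {\em orthogonal bundle} is a reflexive sheaf $E$ with an $\cO_X$-valued quadratic form $Q$ which is non-degenerate, in the sense of \cite{P} section 1, on a big open subset. It is semistable (resp. stable) if every non-zero subsheaf on which $Q$ vanishes has degree $\leq 0$ (resp. $<0$). We denote by $\delta(E) \geq 0$ the largest degree of a subsheaf of $E$. As $\deg E = 0$, the sheaf underlying an orthogonal bundle is semistable if and only if $\delta(E) = 0$.

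\begin{thm} \label{orth}
Every semistable orthogonal bundle $(E,Q)$ on $X$ satisfies
$$ \delta(E) \leq \delta(F_*\cO_X) \qquad \text{and} \qquad L_{\max}(E) \leq \frac{\kappa}{2}. $$
The first bound is attained on every $X$. The second is attained if $\Omega_X$ is strongly semistable.
\end{thm}

\begin{proof}
Let $E^+ \subset E$ be the part of positive slopes in the Harder-Narasimhan filtration, so that $\delta(E) = \deg E^+$. There is no non-zero map from $E^+$ to its dual, so the bilinear form of $Q$ vanishes on $E^+$. Hence $Q$ is additive on $E^+$. Since $Q(fx) = f^2Q(x)$, it defines an $\cO_X$-linear map $E^+ \ra F_*\cO_X$. The form $Q$ vanishes on the kernel $G$ of this map, so all slopes of $G$ are non-positive. This gives the first bound. The slopes of $E/E^+$ are non-positive too. By \eqref{lmax} the strong slopes of $G$ and of $E/E^+$ are at most $\frac{\kappa}{2}$. By Proposition \ref{ideals} (iii) so are those of $E^+/G \subset F_*\cO_X$. This gives the second bound.

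For the last assertions we use a variant of the construction of \cite{P} section 4.2. Let $S$ be the part of positive slopes of $F_*\cO_X$. If $S = 0$, the trivial orthogonal bundle attains the first bound. Otherwise the inclusion $S \subset F_*\cO_X$ is an additive quadratic form $Q_0$ on $S$ which vanishes on no non-zero local section. We equip $E = S \oplus S^*$ with the non-degenerate form
$$ Q(x + x^*) = Q_0(x) + \langle x, x^* \rangle. $$
A non-zero subsheaf on which $Q$ vanishes meets $S$ trivially. It therefore embeds in $S^*$ and has negative degree. So $(E,Q)$ is stable, and $\delta(E) = \deg S = \delta(F_*\cO_X)$.

Suppose finally that $\Omega_X$ is strongly semistable. If $\kappa = 0$, the trivial bundle attains the second bound. If $\kappa>0$, then $S = F_*\cO_X$ by Proposition \ref{ideals} (ii), and $F^*S$ contains the line bundle $I^n \cong K_X$ of degree $\kappa$. Hence $L_{\max}(E) = \frac{\kappa}{2}$.
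\end{proof}

\noindent
{\bf Remark.} Over a curve of genus $g \geq 2$ both bounds equal $g-1$. They are attained by the stable orthogonal bundles of ranks $3$ and $4$ constructed in \cite{P} section 4.

\end{document}
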